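# The super tree property on arbitrarily long countable intervals of cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** From supercompact cardinals we show that, for every countable ordinal $\theta$, it is consistent that the super tree property ITP holds at every regular cardinal in $[\aleph_2,\aleph_{\theta+1}]$. From $\omega$ supercompact cardinals we obtain ITP at every regular cardinal in $[\aleph_2,\aleph_{\omega+1}]$ with $\aleph_\omega$ strong limit. This answers a question of Hachtman and Sinapova and of Adkisson.

## 1. Introduction

Let $\chi$ be regular and uncountable, and let $\lambda\ge\chi$. A *$P_\chi(\lambda)$-list* is a sequence $d=\langle d_z:z\in P_\chi(\lambda)\rangle$ with $d_z\subseteq z$. It is *thin* if every level $\mathrm{Lev}_x(d)=\{d_z\cap x:z\supseteq x\}$ has size less than $\chi$. A set $b\subseteq\lambda$ is an *ineffable branch* if $\{z:d_z=b\cap z\}$ is stationary. The *super tree property* $\mathrm{ITP}(\chi)$ says that for all $\lambda\geq\chi$, every thin $P_\chi(\lambda)$-list has an ineffable branch. It implies the strong tree property, and hence the tree property, at $\chi$.

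### Previous results

Fontanella [Fo] and Unger [U3] showed that ITP holds at every $\aleph_n$, $2\le n<\omega$, in the model of Cummings and Foreman [CF]. Hachtman and Sinapova [HS] forced $\mathrm{ITP}(\aleph_{\omega+1})$ and asked whether the two results can be combined.

Building on Neeman [N], Adkisson [A1] gave two partial answers. In one model, ITP holds at all $\aleph_n$ with $n\geq2$ and the strong tree property holds at $\aleph_{\omega+1}$. In the other, ITP holds at $\aleph_{\omega+1}$ and at all $\aleph_n$ with $n\ge4$. He asked whether even $\mathrm{ITP}(\aleph_2)$ and $\mathrm{ITP}(\aleph_{\omega+1})$ can hold together. Recently [A2], extending work of Golshani and Hayut [GH], he obtained ITP on any countable initial segment of the successors of singular cardinals. That result does not cover successors of regular cardinals.

For the ordinary tree property, Neeman [N] covered the regular cardinals in $[\aleph_2,\aleph_{\omega+1}]$ and Unger [U4] those in $[\aleph_2,\aleph_{\omega\cdot2})$. The longest interval known to us is $[\aleph_2,\aleph_{\omega^2+3}]$, obtained with $\aleph_{\omega^2}$ strong limit by Cummings, Hayut, Magidor, Neeman, Sinapova and Unger [CH+].

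### New results

**Theorem A.** *Suppose there are infinitely many supercompact cardinals. Then in a forcing extension ITP holds at $\aleph_n$ for all $2\le n<\omega$ and at $\aleph_{\omega+1}$, and $2^{\aleph_n}=\aleph_{n+2}$ for all $n<\omega$.*

**Theorem B.** *Suppose $\varkappa$ is supercompact and there are at least $\varkappa^+$ supercompact cardinals above it. For every countable ordinal $\theta$, there is a forcing extension in which ITP holds at every regular cardinal in $[\aleph_2,\aleph_{\theta+1}]$.*

Theorem A answers the questions above from the hypothesis used in [A1]. Theorem B has the same hypothesis as [A2]. For $\theta\ge\omega^2+3$ it is new even for the ordinary tree property. The continuum is large in its models, so it does not subsume the strong limit clause of [CH+].

### Method

The forcing is an iteration of Mitchell forcings [M], analysed through term forcing as in [Ab, CF, N]. At each limit stage $\kappa_\delta$ we also insert exactly $\kappa_\delta$ Cohen reals. There are two main new ingredients.

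The first is a branch theorem for the passage from the iteration to its term forcing (Section 4). The inserted reals are numerous enough to prevent countably closed quotients from adding branches at smaller cardinals. They are also fewer than the degree of closure of the later collapses, which lets us remove the dependence of those collapses on them.

The second converts a failure of ITP at the successor of a singular into a tree with no cofinal chain (Section 6, Step 1). This removes the $\mu^{++}$-closure requirement that is an obstacle in [A1]. The idea of collapsing and then enumerating all branches goes back to Baumgartner, and was used for ITP under PFA by Weiß [W].

We also use the narrow systems of Magidor and Shelah [MS], the late choice of $\aleph_1$ from Sinapova [S] and Neeman [N], an auxiliary collapse as in [A1], and the pigeonhole argument of [GH].

## 2. Preliminaries

Posets are preorders with a distinguished largest element $1$. The terms "$\gamma$-closed" and "$\gamma$-directed closed" refer to families of size less than $\gamma$. Limit ordinals are nonzero. As usual, we argue as if generic filters over $V$ exist. We use the following standard facts, in which $\gamma$ and $\chi$ are regular and uncountable.

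* **(F1)** (Easton) If $\mathbb E$ is $\gamma$-cc and $\mathbb Q$ is $\gamma$-closed, then $\mathbb E$ is $\gamma$-cc after forcing with $\mathbb Q$, and $\mathbb Q$ adds no sequences of ordinals of length $<\gamma$ to the extension by $\mathbb E$.
* **(F2)** [U2, Lemma 2.4] Suppose $\mathbb E\times\mathbb E$ is $\chi$-cc in $W$. If $b\subseteq\lambda$ lies in an $\mathbb E$-extension of $W$ and $b\cap x\in W$ for all $x\in P_\chi(\lambda)^W$, then $b\in W$.
* **(F3)** [C, §14] If $\lambda=\lambda^{<\gamma}>\gamma$ and $\mathbb T$ is separative, $\gamma$-closed and of size at most $\lambda$, then $\mathbb T\times\mathrm{Col}(\gamma,\lambda)$ is forcing equivalent to $\mathrm{Col}(\gamma,\lambda)$.
* **(F4)** [Fr] A stationary subset of $\chi\cap\mathrm{cof}(\omega)$ has closed subsets of every countable successor order type.
* **(F5)** Every club in $P_\chi(\lambda)$ contains, for some $h:[\lambda]^{<\omega}\to\lambda$, all $z\in P_\chi(\lambda)$ that are closed under $h$ and satisfy $z\cap\chi\in\chi$.
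* **(F6)** ([L]; see [CH+, §2.2]) A Laver iteration makes each supercompact $\kappa$ in a given interval *indestructible*, meaning that it stays supercompact after any $\kappa$-directed closed forcing. The iteration preserves the successors of these cardinals.

### Typed products

Consider a family of posets indexed by a set $I$ of *coordinates*. Assign to each factor an infinite regular cardinal, its *type*, so that a factor of type $\sigma$ is $\sigma$-directed closed. The *typed product* $\mathbb S$ consists of those elements of the full product that, for every $\sigma$, differ from $1$ at fewer than $\sigma$ coordinates of type $\sigma$. Its coordinatewise order is denoted $\le_0$.

We identify a condition with its nontrivial entries. We write $p\restriction X$ for restriction to a set of coordinates, and $p\cup q$ for the amalgam of conditions with disjoint supports. The subscripts ${<}\gamma$ and ${\ge}\gamma$ denote restriction to the coordinates of those *types*. Thus $\mathbb S=\mathbb S_{<\gamma}\times\mathbb S_{\ge\gamma}$, and $\mathbb S_{\ge\gamma}$ is $\gamma$-directed closed.

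A regular uncountable $\gamma$ is a *cut* of $\mathbb S$ if every factor of type $<\gamma$ has size $<\gamma$, and one of the following holds:

* no uncountable type is below $\gamma$;
* $\gamma$ is inaccessible and the types below $\gamma$ are bounded in $\gamma$.

By the $\Delta$-system lemma, $\mathbb S_{<\gamma}$ is then $\gamma$-Knaster. Call $\gamma$ *safe* if it is a cut, or if $\gamma=\nu^+$ where $\nu$ is the limit of a strictly increasing $\omega$-sequence of cuts.

An extension $W$ of $V$ is *$\gamma$-covered* if the range of every function in $W$ from an ordinal $<\gamma$ into $V$ is contained in a set in $V$ of $V$-cardinality $<\gamma$. This property passes to intermediate models and implies that a regular $\gamma$ stays regular.

**Lemma 2.1.** *Let $\gamma$ be safe for $\mathbb S$, let $H$ be generic, and let $X\subseteq I$ be in $V$.*

(a) *Every sequence of ordinals of length $<\gamma$ in $V[H]$ lies in $V[H_{<\gamma}]$, and $V[H]$ is $\gamma$-covered.*

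(b) *If $Z\subseteq H$ has size $<\gamma$ in $V[H]$, then some $q\in H_{\ge\gamma}$ satisfies $q\le_0p_{\ge\gamma}$ for all $p\in Z$.*

(c) *Suppose all types in $X$ are $\ge\gamma$, and $W\subseteq V[H\restriction(I\setminus X)]$ is a generic extension of $V$. Then $W$ and $W[H\restriction X]$ have the same sequences of ordinals of length $<\gamma$.*

(d) *Suppose all types in $X$ lie below some cut $\gamma'\le\gamma$. Then $\mathbb S\restriction X$ and its square are $\gamma$-cc in $V[H\restriction(I\setminus X)]$, and hence in every intermediate model.*

*Proof.* (a) For cuts, use (F1) and the chain condition. Now let $\gamma=\nu^+$, where $\nu$ is the limit of cuts $\gamma_n$, and let $g:\nu\to\mathrm{Ord}$. By the case of cuts, $V[H_{<\gamma}]$ contains each $g\restriction\gamma_n$ and is closed under $\omega$-sequences in $V[H]$. So it contains $g$.

Cover $g[\gamma_n]$ by some $Y_n\in V$ of size $<\nu$. Then cover $\{Y_n:n<\omega\}$ by a family in $V$ of fewer than $\gamma_0$ sets, each of size $<\nu$. The union of this family covers the range of $g$.

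(b) Cover $Z$ by a set $Y\in V$ of fewer than $\gamma$ conditions. By closure, some $q\in H_{\geq\gamma}$ is, for each $p\in Y$, either below or incompatible with $p_{\ge\gamma}$. This $q$ works.

(c) By (a), any such sequence in $W[H\restriction X]$ lies in $V[H\restriction(I\setminus X)]$. Since $H\restriction X$ is generic over the latter model, the sequence lies in $W$.

(d) The cardinal $\gamma'$ is a cut of $\mathbb S\times(\mathbb S\restriction X)$. So by (F1), $(\mathbb S\restriction(I\setminus X))_{<\gamma'}\times(\mathbb S\restriction X)^2$ is $\gamma'$-cc in $V[H_{\ge\gamma'}]$. Hence its first factor forces that the second is $\gamma'$-cc. ∎

### Thin sets

A set $b\subseteq\lambda$ is *$\chi$-thin over $W$* if there is $\langle F_x:x\in P_\chi(\lambda)^V\rangle\in W$ such that $|F_x|^W<\chi$ and $b\cap x\in F_x$ for all $x$. The index set is always computed in $V$, so a set that is thin over $W$ is thin over every larger model. Fact (F2) gives the following.

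**Lemma 2.2.** *If $W$ is $\chi$-covered and $\mathbb E^2$ is $\chi$-cc in $W$, then $\mathbb E$ adds no new set that is $\chi$-thin over $W$.* ∎

The next lemma is a variant of branch lemmas in [U1, MS, A1]. We prove it because we need it without a strong limit assumption and without a bound on $|\mathbb E|$.

**Lemma 2.3.** *Let $W$ be $\chi$-covered. In $W$, let $\gamma\le\chi$ be regular and uncountable, let $\mathbb E$ be $\gamma$-cc, and let $\mathbb Q$ be $\gamma$-closed. Suppose that in $W$ either*

(i) *$2^\tau\ge\chi$ for some $\tau<\gamma$, or*

(ii) *$\chi=\nu^+$ for a cardinal $\nu>\gamma$ of cofinality $\omega$.*

*If $E\times K$ is $\mathbb E\times\mathbb Q$-generic over $W$, then every $b\in W[E][K]$ that is $\chi$-thin over $W[E]$ belongs to $W[E]$.*

*Proof.* Suppose not. Working below a condition, assume it is forced that $\dot b\notin W[E]$ and that the $\mathbb E$-name $\dot F$ witnesses thinness. Let $x,x'$ range over $P_\chi(\lambda)^V$. In both $W$ and $W[E]$, any family of fewer than $\chi$ such sets has a common superset of the same kind.

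In $W[E]$, let $P(q,x)\subseteq F_x$ be the set of values that extensions of $q$ force for $\dot b\cap x$. If $x\subseteq x'$, then intersection with $x$ maps $P(q,x')$ onto $P(q,x)$. In $W$, say that $q,q'$ are *separated at $x$* if $\mathbb E$ forces $P(q,x)\cap P(q',x)=\emptyset$. Separation persists when we strengthen $q,q'$ or enlarge $x$.

*(1) For all $q$ and $x$ there is $q'\le q$ with $\Vdash_{\mathbb E}|P(q',x)|=1$.*

Build an antichain $\langle a_k\rangle$ in $\mathbb E$ and a descending sequence $\langle q_k\rangle$ below $q$ with $a_k\Vdash|P(q_k,x)|=1$. The antichain becomes maximal in fewer than $\gamma$ steps. Take a lower bound of the $q_k$.

*(2) For all $q$ and $\zeta<\chi$ there is $x$ with $\Vdash_{\mathbb E}|P(q,x)|\ge|\zeta|$.*

Work in $W[E]$. Since $\dot b$ is new and $|P(q,x)|<\chi$, each $x$ has a superset $x'$ such that every member of $P(q,x)$ has two extensions in $P(q,x')$. Build an increasing sequence $\langle x_i:i\le\zeta\rangle$ in which $x_{i+1}$ is so related to $x_i$. Fix $y\in P(q,x_\zeta)$. For each $i<\zeta$, some $y_i\in P(q,x_\zeta)$ agrees with $y$ on $x_i$ but not on $x_{i+1}$. These $y_i$ are distinct. By the chain condition, a single $x$ works for all $E$.

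*(3) In $W$, let $\zeta<\chi$ be $2$ or a regular cardinal above $\gamma$. Below any $q$ there are $\zeta$ conditions that are pairwise separated at some $x$.*

For each $i<\zeta$ we build a descending sequence $\langle q_i^k:k<\gamma\rangle$ starting at $q$, taking lower bounds at limits. We also build an antichain $A_i\subseteq\mathbb E$, initially empty.

At step $k$, use (2) to choose $x_k$, containing the earlier ones, with $\Vdash|P(q^k_i,x_k)|\ge\zeta$ for all $i$. By recursion on $i$, we choose $q_i^{k+1}$ so that $P(q_i^{k+1},x_k)$ is forced to be a singleton. If $A_i$ is already maximal, just apply (1). Otherwise, note that the union of the singletons for $i'<i$ is forced to have size $<\zeta$. So there are $q'\le q_i^k$ and $a\in\mathbb E$, incompatible with all members of $A_i$, such that $a$ forces $P(q',x_k)$ to miss that union. Add $a$ to $A_i$ and apply (1) to $q'$.

Each $A_i$ becomes maximal before step $\gamma$. By the choice of $\zeta$, there is $k<\gamma$ such that $\zeta$ many $A_i$ are maximal before step $k$. The corresponding $q_i^k$ are pairwise separated at $x_k$. This proves (3).

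In case (i), take $\tau$ least, so that $2^{<\tau}<\chi$. Use (3) and closure to build a descending tree of conditions indexed by $2^{<\tau}$, in which the immediate successors of each node are separated at some $x$. In case (ii), do the same with the tree $\bigcup_n\prod_{m<n}\zeta_m$, where the $\zeta_m>\gamma$ are regular and cofinal in $\nu$.

In either case the tree has fewer than $\chi$ nodes and at least $\chi$ branches. So a single $x$ witnesses all the separations, and lower bounds along the branches are pairwise separated at $x$. Then $|F_x|\ge\chi$ in $W[E]$, a contradiction. ∎

## 3. The forcing

Let $\theta$ be a countable limit ordinal. An increasing continuous sequence of cardinals $\vec\kappa=\langle\kappa_\xi:\xi\le\theta+1\rangle$ is *admissible* if:

* $\kappa_0=\omega$, and $\kappa_1=\mu^+$ for an infinite cardinal $\mu$;
* $\kappa_{\xi+2}$ is indestructibly supercompact for every $\xi<\theta$;
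* $\kappa_{\delta+1}=\kappa_\delta^+$ for every limit $\delta\le\theta$.

Fix such a sequence throughout Sections 3–5. Put $\Lambda=\kappa_\theta$, and put $J_\xi=[\kappa_{\xi+1},\kappa_{\xi+2})$ for $\xi<\theta$. Let $\sigma_\xi=\kappa_2$ if $\xi$ is a limit, and $\sigma_\xi=\kappa_\xi$ otherwise.

For $\beta\in J_\xi$, let $f(\beta)=2^\lambda$, where $\lambda$ is the least cardinal in $[\beta,\kappa_{\xi+2})$ such that $\beta$ is not a $\lambda$-supercompact cardinal. If there is none, let $f(\beta)=2^{|\beta|}$.

We define a typed product $\mathbb S$ whose coordinates are ordinals below $\Lambda$, together with a second order $\le$ on $\mathbb S$. The definition is by recursion on the coordinates. Write $\mathbb P_\beta=(\mathbb S\restriction\beta,\le)$, with forcing relation $\Vdash_\beta$.

| Coordinate $\beta$ | Factor | Type |
|---|---|---|
| $0$ | $\mathrm{Col}(\omega,\mu)$ | $\omega$ |
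| $\kappa_\delta\le\beta<\kappa_\delta+\kappa_\delta$, for limit $\delta<\theta$ | $\mathrm{Add}(\omega,1)$ | $\omega$ |
| odd $\beta\in J_\xi$ | $\mathrm{Add}(\sigma_\xi,1)^V$ | $\sigma_\xi$ |
| even $\beta\in J_\xi$ | $\mathbb P_\beta$-names for conditions in $\mathrm{Col}(\kappa_{\xi+1},f(\beta))^{V^{\mathbb P_\beta}}$ | $\kappa_{\xi+1}$ |

Coordinates in the last row are *collapse coordinates*, and the others are *ground coordinates*. In the last row we use nice names, ordered by $\tau'\le\tau$ iff $\Vdash_\beta\tau'\supseteq\tau$. Whenever we describe a name, we mean an equivalent nice name. Let $R$ be the set of coordinates of type $\omega$.

Put $q\le p$ if $q(\beta)\le p(\beta)$ at every ground coordinate and $q\restriction\beta\Vdash_\beta q(\beta)\supseteq p(\beta)$ at every collapse coordinate. Our forcing is the iteration
$$\mathbb P=\mathbb P(\vec\kappa)=(\mathbb S,\le).$$

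By induction, $\mathbb P_\beta\in V_{\kappa_{\xi+2}}$ for $\beta\in J_\xi$. Hence $\kappa_1$ and all $\kappa_{\xi+2}$ are cuts, and every $\kappa_{\xi+1}$ with $\xi\le\theta$ is safe. Lemma 3.1 below, applied to the coordinates below $\beta$, shows that $\mathbb P_\beta$ is a projection of $(\mathbb S\restriction\beta,\le_0)$. So by Lemma 2.1, $\mathbb P_\beta$ preserves the regularity of $\kappa_{\xi+1}$. The factor at $\beta$ therefore has the required directed closure, and the recursion is legitimate.

### Intermediate orders

A *scheme* $e$ assigns to each collapse coordinate $\beta$ a set $X_\beta\subseteq\beta$ and a condition $c_\beta$ supported on $(R\cap\beta)\setminus X_\beta$. We require that $X_{\beta'}\subseteq X_\beta$ and $c_{\beta'}=1$ whenever $\beta'\in X_\beta$ is a collapse coordinate. Put $e_\beta(q)=(q\restriction X_\beta)\cup c_\beta$.

Define $q\le_ep$ if $q(\beta)\le p(\beta)$ at ground coordinates and
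$$e_\beta(q)\Vdash_\beta q(\beta)\supseteq p(\beta)$$
at collapse coordinates. Write $q\equiv_ep$ if $q\le_ep$ and $p\le_eq$.

A set $X\subseteq\Lambda$, and in particular an ordinal $\alpha\leq\Lambda$, is identified with the scheme $X_\beta=X\cap\beta$, $c_\beta=1$. So $\le_0$ is the product order, as before, and $\le_\Lambda$ is $\le$.

**Lemma 3.1.** *Let $e$ be a scheme.*

(a) *$\le_e$ is a preorder containing $\le_0$.*

(b) *$q\equiv_eq'$ iff $q$ and $q'$ agree at all ground coordinates and $e_\beta(q)\Vdash_\beta q(\beta)=q'(\beta)$ at all collapse coordinates.*

(c) *If $q\le_ep$, then there is $q'\le_0p$ with $q'\equiv_eq$.*

*Proof.* If $\beta'\in X_\beta$ is a collapse coordinate, then $e_{\beta'}(q)$ is a restriction of $e_\beta(q)\restriction\beta'$. Hence
$$q\restriction\beta\le_ep\restriction\beta\quad\text{implies}\quad e_\beta(q)\le e_\beta(p).$$
This gives transitivity and the forward direction of (b). It also gives the backward direction: clearly $q\le_eq'$, and $q'\restriction\beta\le_eq\restriction\beta$ follows by induction on $\beta$.

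For (c), let $q'$ agree with $q$ at ground coordinates. At collapse coordinates in the support of $p$ or $q$, let $q'(\beta)$ name $q(\beta)$ if $q(\beta)\supseteq p(\beta)$, and $p(\beta)$ otherwise. Then apply (b). ∎

Fix a $\le_0$-generic filter $H$. By (c), its $\le_e$-upward closure $H^e$ is $\le_e$-generic. Put $N_e=V[H^e]$. More generally, if ${\le_{e'}}\subseteq{\le_e}$, then the identity is a projection between these orders, and $H^{e'}$ is generic over $N_e$ for the quotient $(H^e,\le_{e'})$.

Any $\le_e$-lower bound of two conditions with disjoint supports is below their amalgam. So filters are closed under amalgams.

Put $G=H^\Lambda$, $G_\alpha=G\cap\mathbb P_\alpha$ and $N=V[G]$. The models $N_\alpha$ *decrease* from $N_0=V[H]$ to $N_\Lambda=N$. If a single member of $H$ is $\le_0$-below every $c_\beta$ of a scheme $e$, then $H\subseteq H^e\subseteq G$, and so $N\subseteq N_e$.

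By Lemma 2.1, each $\kappa_{\xi+1}$ is regular in $N$. The forcing makes $\mu$ countable and collapses every cardinal in $J_\xi$ to $\kappa_{\xi+1}$. Therefore
$$N\models\kappa_\xi=\aleph_\xi\qquad(\xi\le\theta+1).$$

### Closed quotients

In $V[G_\alpha]$, let $\mathbb T^\alpha$ be the set of conditions supported on collapse coordinates $\ge\alpha$. Order it by $u\le u'$ iff $r\cup u\le_\alpha u'$ for some $r\in G_\alpha$. Let $\mathbb A^\alpha$ be the restriction of $\mathbb S$ to the ground coordinates $\ge\alpha$. Splitting a condition into its three parts gives a dense embedding
$$(\mathbb S,\le_\alpha)\longrightarrow(\mathbb P_\alpha*\dot{\mathbb T}^\alpha)\times\mathbb A^\alpha.\tag{3.1}$$

**Lemma 3.2.** *Let $\gamma=\kappa_{\xi+1}$, and suppose every collapse coordinate $\ge\alpha$ has type $\ge\gamma$. Then $\mathbb T^\alpha$ is $\gamma$-directed closed and separative in $V[G_\alpha]$.*

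*Proof.* Let $\{u_i:i<\tau\}$ be directed, where $\tau<\gamma$. By Lemma 2.1(a), it is contained in some $Y\subseteq\mathbb T^\alpha$ with $Y\in V$ and $|Y|<\gamma$. Choose names $\dot u_i$ and $r\in G_\alpha$ forcing these facts.

For each $\beta$ in the support of a member of $Y$, define $u(\beta)$ as follows. If $r$ is in the $\mathbb P_\beta$-generic filter, it names the union of the values of the names $\dot u_i(\beta)$. Otherwise it names $\emptyset$. This $u$ has a legal support and is a lower bound. We call it *the union of the $\dot u_i$ below $r$*.

For separativity, suppose $u\not\le u'$. Choose $v\le_0u$ so that at each $\beta$ in the support of $u'$, it is forced that $v(\beta)$ is incompatible with $u'(\beta)$ unless $u(\beta)\supseteq u'(\beta)$. Any $r\in G_\alpha$ witnessing that $v$ and $u'$ have a common extension would witness $u\le u'$. So $v$ and $u'$ are incompatible. ∎

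From now on $\chi\ge\kappa_2$ is a regular member of $\vec\kappa$. Call $(\alpha,\gamma)$ *suitable for $\chi$* if:

* $\gamma\le\chi$ is an uncountable regular member of $\vec\kappa$;
* every collapse coordinate $\ge\alpha$ has type $\ge\gamma$;
* either $V[G_\alpha]\models2^\tau\ge\chi$ for some $\tau<\gamma$, or $\chi=\kappa_{\delta+1}>\gamma$ for a limit $\delta$.

**Lemma 3.3.** *Let $(\alpha,\gamma)$ be suitable for $\chi$, and let $Y$ be the set of coordinates $\ge\alpha$ of type $<\gamma$. Let $e$ be a scheme with $\alpha\cap\beta\subseteq X_\beta$ and $X_\beta\cap Y=\emptyset$ for all $\beta$. Then every $b\in N_\alpha$ that is $\chi$-thin over $N_e$ belongs to $N_e$.*

*Proof.* We have ${\le_\alpha}\subseteq{\le_e}$. The set $Y$ consists of ground coordinates, and $\mathbb E=\mathbb S\restriction Y$ splits off as a product factor of both orders. Let $W_e\subseteq W_\alpha$ be the extensions by the complementary factors. With $E=H\restriction Y$, we have $N_e=W_e[E]$ and $N_\alpha=W_\alpha[E]$.

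Either $\gamma$ is a cut, or $\gamma=\kappa_{\delta+1}$ for a limit $\delta$. In the second case $\alpha\ge\kappa_\delta$, so the only possible types in $Y$ are $\omega$ and $\kappa_2$. In both cases, $\mathbb E$ is $\gamma$-cc in $W_e$ by Lemma 2.1(d).

Let $Z$ be the set of coordinates $\ge\alpha$ outside $Y$. Then
$$V[G_\alpha]\subseteq W_e\subseteq W_\alpha\subseteq V[G_\alpha][H\restriction Z].$$
By Lemma 2.1(c), these models have the same sequences of ordinals of length $<\gamma$.

Let $\mathbb Q=H^e\cap\mathbb T^\alpha\in W_e$, ordered as in $\mathbb T^\alpha$, and let $K=H^\alpha\cap\mathbb T^\alpha$. Restriction to the collapse coordinates $\ge\alpha$ projects the quotient leading from $W_e$ to $W_\alpha$ onto $\mathbb Q$. Indeed, suppose $p$ is in that quotient and $u\in\mathbb Q$ extends its restriction, as witnessed by $r\in G_\alpha$ with $r\le p\restriction\alpha$. The amalgam of $r$, $u$ and the ground entries of $p$ at coordinates $\geq\alpha$ lies in $H^e$ and is $\le_\alpha p$.

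So $K$ is $\mathbb Q$-generic over $W_e$, and $W_\alpha=W_e[K]$ by (3.1). By Lemma 2.3, it remains to show that $\mathbb Q$ is $\gamma$-closed in $W_e$.

Let $\langle u_i:i<\tau\rangle\in W_e$ be descending in $\mathbb Q$, with $\tau<\gamma$. This sequence lies in $V[G_\alpha]$. Choose $q_i\in H$ with $q_i\le_eu_i$. By Lemma 2.1(b), some $q\in H\restriction Z$ is $\le_0$-below every $q_i\restriction Z$. The coordinates in $Y$ play no role in $q_i\le_eu_i$, so $(q_i\restriction\alpha)\cup q\le_eu_i$. Thus $V[G_\alpha]$ satisfies
$$\forall i<\tau\ \exists r'\in G_\alpha\ \ (r'\cup q\le_eu_i).$$
Choose $r\in G_\alpha$ forcing this statement along with the facts used in Lemma 3.2. Let $u$ be the union of the $\dot u_i$ below $r$.

Let $\beta\ge\alpha$ be a collapse coordinate, and let $g$ be any $\mathbb P_\beta$-generic filter containing $e_\beta(r\cup q)$. For each $i$, the filter $g$ contains a witness $r'$ to the displayed statement, and so it contains $e_\beta(r'\cup q)$. Hence the value of $q(\beta)$ contains the value of every $\dot u_i(\beta)$, and therefore that of $u(\beta)$.

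So $r\cup q\le_eu$. Since $r\cup q\in H^e$, the lower bound $u$ belongs to $\mathbb Q$. ∎

## 4. The branch theorem

**Theorem 4.1.** *Let $b$ be $\chi$-thin over $N$.*

(a) *If $\chi=\kappa_{\xi+2}$ and $b\in N_\chi$, then $b\in N$.*

(b) *If $\chi=\kappa_{\delta+1}$ for a limit $\delta\le\theta$ and $b\in V[H]$, then $b\in N$.*

Throughout this section, fix $b\in V[H]$ that is $\chi$-thin over $N$, and fix an $(\mathbb S,\le_0)$-name $\dot b$ for it. Write $q\approx q'$ if $q$ and $q'$ force, in the order $\le_0$, the same statements of the form $\zeta\in\dot b$.

Let ${\sim}\in V$ be a binary relation on $\mathbb S$. A condition $p$ is *stable for $\sim$* if $q\approx q'$ whenever $q,q'\le_0p$ and $q\sim q'$. The relation is *harmless* if some $p\in H$ is stable for it. Subrelations and finite unions of harmless relations are harmless.

**Lemma 4.2.** *For every scheme $e$, we have $b\in N_e$ iff $\equiv_e$ is harmless.*

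*Proof.* Suppose $p\in H$ forces that $\dot b$ is the value of the $\le_e$-name $\tau$ under $H^e$. By Lemma 3.1(c), a condition $q\le_0p$ forces $\zeta\in\dot b$ iff it forces $\zeta\in\tau$ in the order $\le_e$. So $p$ is stable for $\equiv_e$.

Conversely, let $p\in H$ be stable. We claim that
$$b=\{\zeta:\text{some }q\in H^e\text{ with }q\le_0p\text{ forces }\zeta\in\dot b\},$$
which puts $b$ in $N_e$. The inclusion $\subseteq$ is clear. If the other inclusion fails, there are $q_0,q_1\in H^e$, both $\le_0p$, that decide some statement $\zeta\in\dot b$ in opposite ways. Take $q\le_eq_0,q_1$. By Lemma 3.1(c), there are $q_k'\le_0q_k$ with $q_0'\equiv_eq\equiv_eq_1'$. This contradicts stability. ∎

Let $\eta$ be safe. Call $\sim$ *$\eta$-high* if whenever $q\sim q'$, we have $q_{<\eta}=q'_{<\eta}$ and
$$s\cup q_{\ge\eta}\sim s\cup q'_{\ge\eta}\quad\text{for all }s\le_0q_{<\eta}\text{ in }\mathbb S_{<\eta}.$$

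**Lemma 4.3.** *If $\langle\sim_i:i<\tau\rangle\in V$ is a sequence of harmless $\eta$-high relations and $\tau<\eta$, then their union is harmless.*

*Proof.* Choose $p^i\in H$ stable for $\sim_i$. By Lemma 2.1(b), choose $t\in H_{\ge\eta}$ below every $p^i_{\ge\eta}$. In $V$, define the open sets
$$D_i=\{s\in\mathbb S_{<\eta}:s\cup t\text{ is stable for }\sim_i\}.$$
The filter $H_{<\eta}$ meets all of them, and some $s^*\in H_{<\eta}$ forces this. So every $D_i$ is dense below $s^*$.

Let $q,q'\le_0s^*\cup t$ with $q\sim_iq'$. For every $s\in D_i$ below $q_{<\eta}$, we have $s\cup q_{\ge\eta}\approx s\cup q'_{\ge\eta}$. These conditions are predense below $q$ and $q'$ respectively, so $q\approx q'$. Thus $s^*\cup t\in H$ is stable for the union. ∎

Call $\eta$ a *threshold* if $\eta=\kappa_3$ or $\eta=\kappa_{\delta+1}$ for a limit $\delta<\theta$. A threshold has two properties that we need:
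$$|R\cap\eta|<\eta,\qquad\text{and every collapse coordinate }\ge\eta\text{ has type }\ge\eta.\tag{4.1}$$

For $\alpha\le\eta$, write $q\sim_{\alpha,\eta}q'$ if $q$ and $q'$ are identical except at collapse coordinates $\beta\ge\eta$, and at those coordinates
$$q\restriction(\alpha\cup(R\cap\eta))\Vdash_\beta q(\beta)=q'(\beta).$$

**Lemma 4.4.** *Suppose $(\alpha,\gamma)$ is suitable for $\chi$ and $b\in N_\alpha$. Then the union of the relations $\sim_{\alpha,\eta}$, over all thresholds $\eta\ge\alpha$, is harmless.*

*Proof.* There are countably many thresholds, and each $\sim_{\alpha,\eta}$ is $\kappa_1$-high. So by Lemma 4.3 it suffices to treat a single $\eta$.

For $c$ supported on $R\cap[\alpha,\eta)$, let $e(c)$ be the scheme with $X_\beta=\alpha\cap\beta$, with $c_\beta=c$ for $\beta\ge\eta$, and with $c_\beta=1$ for $\beta<\eta$. Write $q\sim_cq'$ if:

* $q$ and $q'$ are identical except at collapse coordinates $\ge\eta$;
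* $q\le_0c$ and $q\equiv_{e(c)}q'$.

By (4.1) and Lemma 3.1(b), there are fewer than $\eta$ relations $\sim_c$, each is $\eta$-high, and their union contains $\sim_{\alpha,\eta}$.

If $c\notin H$, then any member of $H$ incompatible with $c$ is vacuously stable for $\sim_c$. If $c\in H$, then $N\subseteq N_{e(c)}$, so $b$ is thin over $N_{e(c)}$. Lemma 3.3 then gives $b\in N_{e(c)}$, and $\sim_c$ is harmless by Lemma 4.2. Now apply Lemma 4.3. ∎

**Lemma 4.5.** *Suppose $(\alpha,\kappa_1)$ is suitable for $\chi$ and $b\in N_\alpha$. Suppose also that either $\alpha$ is a threshold, or $\alpha=0$ and $\chi>\kappa_3$. Then $b\in N$.*

*Proof.* Let $X=\alpha\cup(\Lambda\setminus R)$. By Lemma 3.3, $b\in N_X$.

If $\alpha=0$, we also use the scheme $e^*$ with all $c_\beta=1$, with $X_\beta=R\cap\beta$ for $\beta<\kappa_3$, and with $X_\beta=\emptyset$ otherwise. The orders $\le_0$ and $\le_{e^*}$ both factor at the coordinate $\kappa_3$, and their upper factors coincide. So $V[H]$ is an extension of $N_{e^*}$ by a poset of size at most $\kappa_3<\chi$. By Lemma 2.2, $b\in N_{e^*}$.

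By Lemmas 4.2 and 4.4, choose $p\in H$ that is stable for $\equiv_X$, for all $\sim_{\alpha,\eta}$, and, if $\alpha=0$, for $\equiv_{e^*}$. We show that $p$ is stable for $\equiv_\Lambda$. By Lemma 4.2 this suffices.

Let $q,q'\le_0p$ with $q\equiv_\Lambda q'$. They have the same ground entries. Let $c=q\restriction(R\setminus\alpha)$, which has finite support. Define $q^*\le_0p$ with the same ground entries as $q$. At each collapse coordinate $\beta$ in the support of $q$ or $q'$, let $q^*(\beta)$ name $q'(\beta)$ if $c\restriction\beta$ is in the generic filter, and $q(\beta)$ otherwise.

A $\mathbb P_\beta$-generic filter containing both $q\restriction(X\cap\beta)$ and $c\restriction\beta$ contains $q\restriction\beta$. It therefore gives $q(\beta)$ and $q'(\beta)$ the same value. Hence $q\restriction(X\cap\beta)\Vdash_\beta q^*(\beta)=q(\beta)$. So $q\equiv_Xq^*$, and $q\approx q^*$.

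It remains to pass from $q^*$ to $q'$, using the fact that $c\restriction\beta\Vdash_\beta q^*(\beta)=q'(\beta)$. Let $\eta_0=\max(\alpha,\kappa_3)$. Let $\eta_1<\dots<\eta_m$ list the thresholds $\kappa_{\delta+1}>\eta_0$ for which the support of $c$ meets $[\kappa_\delta,\kappa_{\delta+1})$, and let $\eta_{m+1}=\Lambda$. The intervals $[\kappa_\delta,\kappa_{\delta+1})$, for limit $\delta$, cover $R\setminus\kappa_3$ and contain no collapse coordinates. So $c\restriction\beta=c\restriction\eta_l$ for every collapse coordinate $\beta\in[\eta_l,\eta_{l+1})$. Put
$$q^l=(q'\restriction\eta_l)\cup(q^*\restriction[\eta_l,\Lambda))\le_0p.$$
Then $q^l\sim_{\alpha,\eta_l}q^{l+1}$ for $l\le m$, and $q^{m+1}=q'$. Finally, $q^*\equiv_0q^0$ if $\alpha$ is a threshold, and $q^*\equiv_{e^*}q^0$ if $\alpha=0$. Therefore
$$q\approx q^*\approx q^0\approx\dots\approx q^{m+1}=q'.\qquad∎$$

*Proof of Theorem 4.1.* Part (b) is Lemma 4.5 with $\alpha=0$.

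For (a), let $\delta=\xi+\omega$. In $V[G_\chi]$ we have $2^{\sigma_\xi}\ge\chi$, and $\sigma_\xi<\kappa_{\xi+1}$. So $(\chi,\kappa_{\xi+1})$ is suitable for $\chi$. Every coordinate in $[\chi,\kappa_\delta)$ has type at least $\kappa_{\xi+1}$. Hence Lemma 3.3 gives $b\in N_{\kappa_\delta}$. If $\delta=\theta$, we are done.

Otherwise put $\alpha=\kappa_\delta$ and $\eta=\kappa_{\delta+1}$. The pair $(\alpha,\kappa_{\xi+1})$ is suitable for $\chi$, so some $p\in H$ is stable for both $\equiv_\alpha$ and $\sim_{\alpha,\eta}$. Every coordinate in $[\alpha,\eta)$ is in $R$. Thus, if $q,q'\le_0p$ and $q\equiv_\eta q'$, then
$$q\ \sim_{\alpha,\eta}\ (q\restriction\alpha)\cup(q'\restriction[\alpha,\Lambda))\ \equiv_\alpha\ q'.$$
So $p$ is stable for $\equiv_\eta$, and $b\in N_\eta$.

In $V[G_\eta]$, the inserted Cohen reals give $2^\omega\ge\kappa_\delta>\chi$. So $(\eta,\kappa_1)$ is suitable for $\chi$, and Lemma 4.5 gives $b\in N$. ∎

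## 5. Successors of regular cardinals

**Theorem 5.1.** *For every admissible $\vec\kappa$ and every $\xi<\theta$, the poset $\mathbb P(\vec\kappa)$ forces $\mathrm{ITP}(\kappa_{\xi+2})$.*

*Proof.* Put $\chi=\kappa_{\xi+2}$ and $\gamma=\kappa_{\xi+1}$. Let $d\in N$ be a thin $P_\chi(\lambda)$-list.

Split $\mathbb A^\chi=\mathbb U\times\mathbb L$ into its factors of type $\ge\chi$ and of type $<\chi$. The poset $\mathbb L$ is a product of Cohen forcings whose types are among $\omega,\kappa_2,\gamma$. By (3.1),
$$N_\chi=V_1[G_\chi][K][L],$$
where $V_1=V[U]$ and $K$ is $\mathbb T^\chi$-generic. By indestructibility, $\chi$ is supercompact in $V_1$, and $V_1$ has the same $V_\chi$ as $V$. By Lemmas 3.2 and 2.1(c), $\mathbb T^\chi$ is $\chi$-directed closed in $V_1[G_\chi]$.

**Choosing the embedding.** Work in $V_1$. Take a regular $\lambda_0>\lambda$ with $\mathbb P\in H(\lambda_0)$, and put $\lambda_1=2^{2^{\lambda_0}}$. Let $j:V_1\to M$ be the ultrapower by a normal fine measure on $P_\chi(\lambda_1)$, chosen with $j(\chi)$ least possible.

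By closure, $\chi$ is $\lambda_0$-supercompact in $M$. By Menas's argument, it is not $\lambda_1$-supercompact there: a witnessing measure in $M$ would be one in $V_1$, and its embedding would send $\chi$ below $((2^{\lambda_1})^+)^M<j(\chi)$.

The definition of $f\restriction J_\xi$ depends only on $V_\chi$. So $\lambda^*=j(f)(\chi)$ equals $(2^{\lambda'})^M$ for some $\lambda'>\lambda_0$. In particular, $(\lambda^*)^{<\gamma}=\lambda^*\ge|\mathbb T^\chi|$ in $M[G_\chi]$.

**Lifting the embedding.** In $M$, the iteration $j(\mathbb P_\chi)$ has last block $[\gamma,j(\chi))$ and has $\mathbb P_\chi$ as an initial segment. By elementarity and the analysis of Section 3, it is a projection of
$$(\mathbb P_\chi*\dot{\mathbb T}^*)\times\mathbb A^*.$$
Here $\mathbb A^*$ is a product of Cohen forcings of type $\sigma_\xi$, and $\mathbb T^*$ is the term poset for the collapse coordinates in $[\chi,j(\chi))$. The poset $\mathbb T^*$ is $\gamma$-closed in $M[G_\chi]$. It is also $\gamma$-closed in $V_1[G_\chi]$, because $M[G_\chi]$ is closed under $\chi$-sequences there.

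The coordinate $\chi$ contributes to $\mathbb T^*$ a product factor equivalent to $\mathrm{Col}(\gamma,\lambda^*)^{M[G_\chi]}$. Applying (F3) to this factor, we see that in $M[G_\chi]$ the poset $\mathbb T^*$ is equivalent to $\mathbb T^\chi\times\mathbb T^*$. Under this equivalence, the $\mathbb T^\chi$-generic is computed from the collapse generic at the coordinate $\chi$.

Also $j(\mathbb L)\cong\mathbb L\times\mathbb L^*$, where $j(l)$ corresponds to $(l,1)$. Put $\mathbb B=\mathbb A^*\times\mathbb L^*$. Up to an isomorphism in $V_1$, this is a product in $V$ of Cohen forcings whose types are at most $\gamma$ and are among $\omega,\kappa_2,\sigma_\xi,\gamma$. So Lemma 2.1 applies to $\mathbb S\times\mathbb B$ at every uncountable regular member of $\vec\kappa$.

Force $B=A^*\times L^*$ over $V[H]$, and then force a $\mathbb T^*$-generic $T$. From $G_\chi$, $K\times T$ and $A^*$ we obtain a $j(\mathbb P_\chi)$-generic $G^*$ over $M$ that extends $G_\chi$ and satisfies $K\in M[G^*]$. Conditions in $\mathbb P_\chi$ have bounded support, so $j$ lifts to $V_1[G_\chi]\to M[G^*]$.

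In $M[G^*]$, the set $j[K]$ is a directed subset of $j(\mathbb T^\chi)$ of size $<j(\chi)$, so it has a lower bound. Force a $j(\mathbb T^\chi)$-generic $K^*$ containing this bound. Then $j$ lifts to
$$j:N_\chi\to M^*=M[G^*][K^*][L\times L^*].$$

**The branch.** Since $P_\chi(\lambda)^{V_1}=P_\chi(\lambda)^V\subseteq\mathrm{dom}(d)$, the set $z^*=j[\lambda]$ is in $\mathrm{dom}(j(d))$. Let
$$b=\{\zeta<\lambda:j(\zeta)\in j(d)_{z^*}\}\in M^*.$$
For $x\in P_\chi(\lambda)^V$ we have $j(d)_{z^*}\cap j(x)\in j(\mathrm{Lev}_x(d))=j[\mathrm{Lev}_x(d)]$. Hence $b\cap x\in\mathrm{Lev}_x(d)$, and $b$ is $\chi$-thin over $N$. We bring $b$ down to $N$ in four steps.

1. In $M[G^*]$, the poset $j(\mathbb L)$ is $j(\chi)$-cc and $j(\mathbb T^\chi)$ is $j(\chi)$-closed. Since $\lambda<j(\chi)$, (F1) gives $b\in M[G^*][L\times L^*]\subseteq N_\chi[B][T]$.

2. Write $N_\chi[B]=W[E]$. Here $E$ is generic for the product $\mathbb E$ of the factors of $\mathbb L\times\mathbb B$ of type $<\gamma$, and $W$ extends $V_1[G_\chi][K]$ by the factors of type $\gamma$. By Lemma 2.1(c), $\mathbb T^*$ is $\gamma$-closed in $W$. By Lemma 2.1(d), $\mathbb E$ is $\gamma$-cc in $W$; note that if $\gamma$ is not a cut, then $\xi$ is a limit and the types in $\mathbb E$ are at most $\kappa_2$. Since $2^{\sigma_\xi}\ge\chi$ in $W$, Lemma 2.3 gives $b\in N_\chi[B]$.

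3. Lemmas 2.1(d) and 2.2 give $b\in N_\chi$.

4. Theorem 4.1(a) gives $b\in N$.

Now let $h:[\lambda]^{<\omega}\to\lambda$ be in $N$. The set $z^*$ is closed under $j(h)$, it satisfies $z^*\cap j(\chi)=\chi$, and $j(d)_{z^*}=j(b)\cap z^*$. By elementarity, some $z\in\mathrm{dom}(d)$ is closed under $h$ and satisfies $z\cap\chi\in\chi$ and $d_z=b\cap z$. By (F5), $b$ is an ineffable branch in $N$. ∎

## 6. Successors of singular cardinals

**Theorem 6.1.** *Let $\varkappa<\kappa^*<s_0<s_1<\cdots$ be indestructibly supercompact. Put $\nu=\sup_ns_n$ and $\Omega=\nu^+$. There is an infinite cardinal $\mu<\varkappa$ with the following property. Whenever $\vec\kappa$ is admissible, $\kappa_1=\mu^+$, $\kappa_2=\kappa^*$, and all but finitely many $s_n$ occur in $\vec\kappa$, the poset $\mathbb P(\vec\kappa)$ forces $\mathrm{ITP}(\Omega)$.*

For any such sequence, $\Omega=\kappa_{\delta+1}$ for some limit $\delta$.

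*Proof.* Suppose not. For each infinite cardinal $\mu<\varkappa$, choose a counterexample $\vec\kappa^\mu$, with typed product $\mathbb S^\mu$. Choose also $\lambda_\mu$ and a condition $p_\mu$ forcing in $\mathbb P(\vec\kappa^\mu)$ that some thin $P_\Omega(\lambda_\mu)$-list has no ineffable branch.

Fix $n_\mu$ so that $s_n$ occurs in $\vec\kappa^\mu$ for all $n\ge n_\mu$. The $\le_0$-cone below $p_\mu$ is the typed product of the cones below its entries. Write it as $\mathbb L_\mu\times\mathbb U_\mu$, where $\mathbb L_\mu$ consists of the coordinates below $s_{n_\mu+1}$. Then $|\mathbb L_\mu|<\nu$.

Call a factor *exceptional* if it is a cone in $\mathrm{Add}(\omega,1)$ or $\mathrm{Add}(\kappa^*,1)$. Every nonexceptional factor of $\mathbb U_\mu$ has type at least $s_{n_\mu}$. If its type is $\kappa^\mu_\xi$, then its coordinate is below $\kappa^\mu_{\xi+2}$.

Fix $\lambda'$ above every $2^{|\mathbb S^\mu|+\lambda_\mu}$. Let $\mathbb U$ be the typed product of all factors of all the $\mathbb U_\mu$, together with one further factor $\mathrm{Col}(\Omega,\lambda')$ of type $\Omega$. The previous paragraph gives:

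$(\dagger)$ *Every $s_n$ is a cut of $\mathbb U$, and $\mathbb U$ has at most $s_{n+1}$ nonexceptional factors of type below $s_n$.*

Indeed, $\mathbb U$ has at most $\varkappa$ types, and $\mathbb U_\mu$ contributes a nonexceptional factor of type below $s_n$ only when $n>n_\mu$. In that case $s_n$ and $s_{n+1}$ both occur in $\vec\kappa^\mu$.

Similarly, all but finitely many $s_n$ are cuts of $\mathbb L_\mu\times\mathbb U$. So $\Omega$ is safe for this product.

By a *tree order* on a subset of $\Omega\times\nu$ we mean a transitive relation that strictly increases the first coordinate, called the *level*, and in which the predecessors of each point form a chain. A chain is *cofinal* if its levels are unbounded in $\Omega$.

**Step 1. From a list to a tree.** We claim that for each $\mu$, the poset $\mathbb L_\mu\times\mathbb U$ forces that there are a tree order $\prec_\mu$ on $\Omega\times\nu$ and a club $D\subseteq\Omega$ such that:

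* **(T1)** there is no cofinal chain;
* **(T2)** for every $\beta\in D$ of uncountable cofinality, the set of levels of some chain contains a club in $\beta$.

Work in such an extension. It has the form $V[H][C'][Q]$. Here $H$ is $(\mathbb S^\mu,\le_0)$-generic and contains $p_\mu$, $C'$ adds Cohen reals, and $Q$ is generic for a $\kappa^*$-closed poset of $V$. Let $N\subseteq V[H]$ be the induced $\mathbb P(\vec\kappa^\mu)$-extension. Put $\lambda=\lambda_\mu$, and let $d\in N$ be a thin $P_\Omega(\lambda)$-list with no ineffable branch in $N$.

Every set $b$ in this extension that is $\Omega$-thin over $N$ belongs to $N$. To see this, apply Lemma 2.3(ii) with $W=V[H_{\ge\mu^+}]$, with $\gamma=\mu^+$, and with $\mathbb E$ the product of all factors of type $\omega$. This gives $b\in V[H][C']$. Then Lemma 2.2 gives $b\in V[H]$, and Theorem 4.1(b) gives $b\in N$.

The generic surjection from $\Omega$ onto $\lambda'$ has all its proper initial segments in $V$. It yields a continuous $\subseteq$-increasing sequence $\langle x_\alpha:\alpha<\Omega\rangle$ of members of $P_\Omega(\lambda)^V$ with union $\lambda$. It also yields an enumeration $\langle b_\epsilon:\epsilon<\Omega\rangle$ of $P(\lambda)^N$. Consider the pairs
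$$(\alpha,y)\quad\text{with}\quad y\in\mathrm{Lev}_{x_\alpha}(d)\ \text{ and }\ y\ne b_\epsilon\cap x_\alpha\text{ for all }\epsilon<\alpha.\tag{6.1}$$
Order them by $(\alpha,y)\prec(\alpha',y')$ iff $\alpha<\alpha'$ and $y=y'\cap x_\alpha$. Each level has at most $\nu$ pairs, so we may regard this as a tree order $\prec_\mu$ on $\Omega\times\nu$, with any unused points isolated.

The union of the sets $y$ along a cofinal chain would be $\Omega$-thin over $N$, and so would equal some $b_\epsilon$. This contradicts (6.1) at levels above $\epsilon$. So (T1) holds.

No $b_\epsilon$ is ineffable in $N$, and every $x_\beta$ lies in $\mathrm{dom}(d)$. By (F5) in $N$ and a diagonal intersection, there is a club $D_0$ of limit ordinals $\beta<\Omega$ such that for all $\epsilon,\epsilon'<\beta$:

* $d_{x_\beta}\ne b_\epsilon\cap x_\beta$;
* if $b_\epsilon\cap x_\beta=b_{\epsilon'}\cap x_\beta$, then $b_\epsilon=b_{\epsilon'}$.

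Let $D$ be the set of limit points of $D_0$ below $\Omega$. Fix $\beta\in D$ of uncountable cofinality, and put $y=d_{x_\beta}$. For $\epsilon<\beta$, let $g(\epsilon)<\beta$ be least such that $y$ and $b_\epsilon$ differ on $x_{g(\epsilon)}$.

Let $\alpha\in D_0\cap\beta$. All $\epsilon<\alpha$ with $g(\epsilon)>\alpha$ have the same $b_\epsilon\cap x_\alpha$, hence the same $b_\epsilon$, and hence the same $g(\epsilon)$. So $g[\alpha]$ is bounded in $\beta$. Since $\mathrm{cf}(\beta)>\omega$, it follows that the closure points of $g$ form a club in $\beta$. At each closure point $\alpha$, the pair $(\alpha,y\cap x_\alpha)$ satisfies (6.1). These pairs form a chain, which proves (T2).

**Step 2. Narrowing.** Write $\mathbb U=\mathbb U_{\ge\kappa^*}\times\mathbb C$, where $\mathbb C$ adds Cohen reals. Let $W_0$ be an extension by $\mathbb U_{\ge\kappa^*}$. In $W_0$, fix $\mathbb C\times\mathbb L_\mu$-names $\dot\prec_\mu$ as in Step 1. These posets are $\Omega$-cc and $\varkappa<\Omega$, so a single club $D\in W_0$ is forced to satisfy (T2) for every $\mu$.

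By indestructibility, there is $i:W_0\to M$ with critical point $\varkappa$, with $i(\varkappa)>\Omega$, and with $M$ closed under $\Omega$-sequences. Let $\mathbb L^*$ and $\dot\prec^*$ be the entries at index $\nu$ of the images of $\langle\mathbb L_\mu\rangle_\mu$ and $\langle\dot\prec_\mu\rangle_\mu$.

In $W_0$, each $\mathbb L_\mu$ has two factors: a finite-support product of posets of size at most $\mu$, and a $\mu^+$-closed poset. So $\mathbb L^*=\mathbb E\times\mathbb Q$, where $i(\mathbb C)\times\mathbb E$ is $\Omega$-Knaster and $\mathbb Q$ is $\Omega$-closed. Thus forcing over $M$ with $i(\mathbb C)\times\mathbb L^*$ preserves the regularity of $\Omega$ and its stationary subsets.

The ordinal $\beta^*=\sup i[\Omega]$ is below $i(\Omega)$, lies in $i(D)$, and keeps cofinality $\Omega$. By (T2) and elementarity, there is a name $\dot B$ for a $\dot\prec^*$-chain whose levels contain a club in $\beta^*$.

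The map $i\restriction\Omega$ belongs to $M$ and is continuous at the points of $W_0$-cofinality $\omega$, which remain stationary. So it is forced that $i(\alpha)$ is a level of $\dot B$ for unboundedly many $\alpha<\Omega$. Also $i(\nu)=\sup_ni(s_n)$.

By recursion on $\epsilon<\Omega$, choose $(c_\epsilon,a_\epsilon,t_\epsilon)\in i(\mathbb C)\times\mathbb E\times\mathbb Q$, $\alpha_\epsilon<\Omega$ and $m_\epsilon<\omega$. We require that the $t_\epsilon$ descend, that the $\alpha_\epsilon$ increase, and that
$$(c_\epsilon,a_\epsilon,t_\epsilon)\Vdash\dot B\text{ meets }\{i(\alpha_\epsilon)\}\times i(s_{m_\epsilon}).$$
After thinning out, we may assume that these conditions are pairwise compatible and that $m_\epsilon$ is constant. Fix $n\ge m_\epsilon$ such that $|\mathbb L^*|\le i(s_n)$ in $M$.

Factor $i(\mathbb C)\cong\mathbb C\times\mathbb C^*$, with $i(c)$ corresponding to $(c,1)$, and write $c_\epsilon=(c^0_\epsilon,c^1_\epsilon)$. Since $\mathbb C$ is ccc, some $\mathbb C$-generic $C$ contains $c^0_\epsilon$ for unboundedly many $\epsilon$. Put $W=W_0[C]=V[U]$ and $S=\{\alpha_\epsilon:c^0_\epsilon\in C\}$.

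In $W$, let $I$ be the set of pairs $(\mu,l)$ with $|\mathbb L_\mu|\le s_n$ and $l\in\mathbb L_\mu$. Then $|I|\le s_n$. For $r=(\mu,l)\in I$ and $x,y\in\Omega\times s_n$, put $x\prec_ry$ iff $l\Vdash x\mathrel{\dot\prec_\mu}y$. Each $\prec_r$ is a tree order. By (T1), it has no cofinal chain in $W$. We claim that
$$\text{for all }\alpha<\alpha'\text{ in }S\text{ there are }r\in I\text{ and }\zeta,\zeta'<s_n\text{ with }(\alpha,\zeta)\prec_r(\alpha',\zeta').\tag{6.2}$$

Let $\alpha=\alpha_\epsilon$ and $\alpha'=\alpha_{\epsilon'}$. Take a $\mathbb C^*$-generic $C^*$ over $W$ containing $c^1_\epsilon$ and $c^1_{\epsilon'}$, and lift $i$ to $W\to M[C\times C^*]$. Some common extension $l$ of $(a_\epsilon,t_\epsilon)$ and $(a_{\epsilon'},t_{\epsilon'})$ decides the two relevant nodes of $\dot B$. Then $(\nu,l)\in i(I)$ witnesses the image under $i$ of the required statement about $\alpha$ and $\alpha'$. Elementarity gives (6.2).

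**Step 3. A cofinal chain.** We use the mutual genericity argument of [N, Lemma 3.3].

Put $s=s_{n+4}$ and $V_1=V[U_{\ge s}]$. By indestructibility, take an $\Omega$-supercompactness embedding $j:V_1\to M_1$ with critical point $s$. Since $s$ is a cut,
$$j(\mathbb U_{<s})\cong\mathbb U_{<s}\times\mathbb F,$$
where $j(p)$ corresponds to $(p,1)$ and $\mathbb F$ is the typed product over the coordinates outside the range of $j$. The types of $\mathbb F$ are among those of $\mathbb U_{<s}$. By $(\dagger)$, every factor of $\mathbb F$ of type below $s_{n+2}$ is exceptional.

In $V_1$, let $\mathbb F^+$ be the typed product of $s_{n+1}$ copies of each factor of $\mathbb F$. Both $s_{n+1}$ and $s_{n+2}$ are cuts of $\mathbb U_{<s}\times\mathbb F^+$. Let $F^+$ be $\mathbb F^+$-generic over $W$. By Lemma 2.1(a) applied over $V_1$, in $W[F^+]$ the ordinal $s_{n+1}$ is a cardinal and $\mathrm{cf}(\Omega)>s_{n+1}$.

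The filter $F^+$ provides pairwise mutually generic filters $F_k\subseteq\mathbb F$ for $k<s_{n+1}$. In $W[F_k]$, lift $j$ to an embedding $j_k$ with domain $W$, and choose $\beta_k\in j_k(S)$ above $\sup j[\Omega]$. For $r\in I$ and $\zeta<s_n$, put
$$B^k_{r,\zeta}=\{x\in\Omega\times s_n:\ j_k(x)\mathrel{j_k(\prec_r)}(\beta_k,\zeta)\}\in W[F_k].$$
This is a downward closed $\prec_r$-chain. Since $|I|\le s_n<s$, (6.2) and elementarity show that for each $k$, every $\alpha\in S$ is a level of some $B^k_{r,\zeta}$.

If $k\ne k'$, then the levels of $B^k_{r,\zeta}\cap B^{k'}_{r,\zeta}$ are bounded in $\Omega$. Otherwise the two chains would be equal, and would give a cofinal chain in $W[F_k]\cap W[F_{k'}]$, hence in $W$.

Choose $\alpha\in S$ above all these $s_{n+1}$ bounds. For each $k$, choose $(r,\zeta,\zeta')$ with $(\alpha,\zeta')\in B^k_{r,\zeta}$. There are at most $s_n$ triples, so two values of $k$ receive the same one. This contradicts the choice of $\alpha$. ∎

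## 7. Proofs of the main theorems

By (F6), we may assume that all the supercompact cardinals involved are indestructible.

*Proof of Theorem A.* List $\omega$ supercompact cardinals as $\varkappa<\kappa^*<s_0<s_1<\cdots$, with limit $\nu$. Take $\mu$ from Theorem 6.1, and force with $\mathbb P(\vec\kappa)$ for
$$\vec\kappa=\langle\omega,\mu^+,\kappa^*,s_0,s_1,\dots,\nu,\nu^+\rangle.$$
Theorems 5.1 and 6.1 give ITP at every $\aleph_{n+2}$ and at $\aleph_{\omega+1}$.

The Cohen coordinates in $J_n$ give $2^{\aleph_n}\ge\aleph_{n+2}$. Conversely, every subset of $\kappa_n$ in the extension lies in $V[H_{<\kappa_{n+1}}]$. Since $\theta=\omega$, the poset $\mathbb S_{<\kappa_{n+1}}$ has size $\kappa_{n+2}$, and it is $\kappa_{n+1}$-cc. Counting nice names gives $2^{\aleph_n}\le\aleph_{n+2}$. ∎

*Proof of Theorem B.* We may assume that $\theta$ is infinite. We choose the sequence by the method of [GH].

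Let $\mathcal Z$ be a set of supercompact cardinals above $\varkappa$ of order type $\varkappa^+$, and let $\kappa^*=\min\mathcal Z$. For each limit point $\nu$ of $\mathcal Z$ of cofinality $\omega$, fix a cofinal set $Z_\nu\subseteq(\mathcal Z\cap\nu)\setminus\{\kappa^*\}$ of order type $\omega$. Let $\mu_\nu<\varkappa$ be given by Theorem 6.1 for $Z_\nu$.

The limit points of $\mathcal Z$ below its supremum form a club of order type $\varkappa^+$. So $\mu_\nu$ takes a constant value $\mu$ on a stationary set of points of cofinality $\omega$. By (F4), this set has a closed subset $D$ of order type $\theta+1$.

Enumerate $D$ without repetition as $\{\nu_k:k<\omega\}$. Let $Z'_k$ be the tail of $Z_{\nu_k}$ lying above every $\nu_l<\nu_k$ with $l<k$. Put $Z=\{\kappa^*\}\cup\bigcup_kZ'_k$.

The limit points of $Z$ are exactly the members of $D$. Each member of $D$ is clearly a limit point. Conversely, suppose $0<\beta<\max D$ and $\beta\notin D$. Then $\beta'=\sup(D\cap\beta)<\beta$. Let $\nu_k=\min(D\setminus\beta)$. The set $Z'_l$ can meet $(\beta',\beta)$ only if $\nu_l\ge\nu_k$ and $l\le k$, and then it meets that interval in a finite set. So $\beta$ is not a limit point of $Z$.

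It follows that the increasing enumeration of
$$\{\omega,\mu^+\}\cup Z\cup D\cup\{\nu^+:\nu\in D\}$$
is an admissible sequence $\langle\kappa_\xi:\xi\le\theta'+1\rangle$, for some countable limit $\theta'\ge\theta$. Its members with limit index are exactly the $\nu\in D$, and it contains a tail of $Z_\nu$ for each of them.

Force with $\mathbb P(\vec\kappa)$. In the extension, $\kappa_\xi=\aleph_\xi$ for all $\xi\le\theta'+1$. Theorem 5.1 gives ITP at $\aleph_{\xi+2}$ for every $\xi<\theta'$. Since $\mu_\nu=\mu$ for all $\nu\in D$, Theorem 6.1 gives ITP at $\aleph_{\delta+1}$ for every limit $\delta\le\theta'$. These are all the regular cardinals in $[\aleph_2,\aleph_{\theta'+1}]$. ∎
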